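\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tr}{\mathop{\mathrm{tr}}}
\newcommand{\Tr}{\mathop{\mathrm{Tr}}}
\newcommand{\av}{\mathop{\mathrm{av}}\nolimits}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\vs}{\varsigma}
\newcommand{\tn}{|\!|\!|}

\title{Sharp spectral perturbation bounds for bounded
potentials in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
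\maketitle

\begin{abstract}
We determine how far an arbitrary bounded potential can displace the
spectrum of the three-dimensional Laplacian. Once its mean is
subtracted, a potential of relative size $\delta$ changes the
eigenvalues of large index, and the integrated density of states, by a
relative amount $O(\delta^{5/3-\epsilon})$. The exponent $5/3$ is
optimal, so the exponent $2$ suggested by second order perturbation
theory is false. As a consequence the integrated density of states of
any bounded potential has two-term high energy asymptotics with the
remainder $O(E^{-1/6+\epsilon})$, where $1/6$ is again optimal.
\end{abstract}

\section{Introduction}

This paper is about two-sided eigenvalue bounds for perturbations which
are multiplication operators. Let $\lambda_k$ and $\mu_k$ be the
increasingly ordered Dirichlet eigenvalues of $-\Delta$ and $-\Delta+V$
in a cube of side $L$, where $V$ is real, measurable and bounded.
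Weyl's inequality says that
\begin{equation}\label{weyl}
|\mu_k-\lambda_k|\le\delta\lambda_k,\qquad\mbox{if }
\|V\|_\infty\le\delta\lambda_k .
\end{equation}
Veseli\'c \cite{veselic} proved bounds of this kind, absolute and
relative, for form perturbations of general selfadjoint operators, and
in that generality they cannot be improved. For a potential one can try
to do better by subtracting its mean value $\overline V$. In one
dimension this gains nothing, since $\delta\cos2x$ opens a gap of order
$\delta$ at the energy $1$. In three dimensions a single Fourier mode is
resonant for few directions only, and formal second order perturbation
theory suggests an error $\delta^2$.

We will show that the truth lies between these two. In three dimensions,
under the assumption of (\ref{weyl}) and for $k\ge k_0(\delta,\gamma)$,
\begin{equation}\label{main}
|\mu_k-\lambda_k-\overline V|\le C_\gamma\,\delta^{\gamma}\lambda_k
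\qquad\mbox{for every }\gamma<5/3 ,
\end{equation}
and {\em this bound is false for every} $\gamma>5/3$. The constants do
not depend on $V$ or $L$. No smoothness, periodicity or randomness is
assumed.

An equivalent statement concerns the number of eigenvalues per unit
volume. For a fixed bounded $V$ on $\R^3$ having a mean and an integrated
density of states $N_V$, it gives
\begin{equation}\label{twoterm}
N_V(E)=\frac{E^{3/2}}{6\pi^2}-\frac{\overline V E^{1/2}}{4\pi^2}
+O(E^{-1/6+\epsilon}),\qquad E\to\infty ,
\end{equation}
and there is a bounded $V$ for which $1/6$ cannot be increased. We also
obtain a spectral inclusion. For every bounded potential a spectral gap
at the energy $E$ has length $O(E^{-2/3+\epsilon})$.

Inequality (\ref{weyl}) gives the first term of (\ref{twoterm}) only. For
periodic potentials the second term was obtained by Helffer and Mohamed
\cite{helffer} and by Karpeshina \cite{karpeshina}. Parnovski and
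Shterenberg \cite{ps} proved a complete expansion for smooth periodic
and a class of almost periodic potentials, in which the next term has
the order $E^{-1/2}$. These results use the arithmetic of the frequencies
of $V$, and their constants depend on it. The dependence of the density
of states on a weak potential is studied in \cite{hks} for random
operators and in \cite{hislopmarx} for deterministic lattice operators;
the results are H\"older bounds in $\delta$. The scale $\delta^2$ is
reached in \cite{ssw} for independent random potentials. For arbitrary
potentials Frank, Lewin, Lieb and Seiringer \cite{flls} control the sum
of the eigenvalues below $E$ to second order. Differentiating their
estimate in $E$ leaves an error of the order $\delta$ in the number of
eigenvalues, as in (\ref{weyl}).

The proof of (\ref{main}) has three steps. In Sect.~2 we regard one
coordinate as time and study waves which travel in one direction only.
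Their evolution is unitary, and we show that the potential changes their
momenta at an average rate of at most $\delta^{5/3}$. In Sect.~3 this is
turned into a relative form bound of the type used in \cite{veselic},
valid outside a subspace of small dimension. In Sect.~4 a sum rule
converts the approximate conservation of momentum into eigenvalue bounds.

The examples are constructed in Sect.~5, and they explain the exponent.
A plane wave potential of frequency $\theta$ and amplitude $\theta^2$
confines the waves which travel almost parallel to its crests. Two
families of $\theta^{-1}$ such potentials produce wave guides in
$\theta^{-2}$ directions, and their sum has the size
$\delta=\theta^{3/2}$. In each direction one grating of amplitude $b$
reflects the guided waves. The sum of all gratings has the size
$b/\theta$, so we can afford $b=\delta\theta=\delta^{5/3}$.

Several tools are borrowed. These are Young's integral \cite{young}, the
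Whitney decomposition of bilinear restriction theory \cite{tvv},
Cwikel's splitting into a small and a Hilbert--Schmidt part
\cite{cwikel}, trace identities of the Harrell--Stubbe type
\cite{harrell}, and the zero modes of Jackiw and Rebbi \cite{jackiw}.
We do not decide the case $\gamma=5/3$, and we do not claim that the bound
on the gap lengths is optimal.

\section{One-way propagators}

In Sections 2 and 3 we suppose $\|V\|_\infty\le\delta$, fix a small
$\epsilon>0$ and set
\[
\theta=\delta^{2/3},\qquad \varrho=\delta^{-\epsilon}/\theta .
\]
The number $\delta$ is sufficiently small, and $V$ has the period
$L\ge L_0(\delta,\epsilon)$ in each variable. Operators act on functions
in the period cell with quasiperiodic boundary conditions, and
$D=-i\nabla$. The constants in $\lesssim$ may depend on $\epsilon$ and on
fixed smooth functions, but not on $\delta$, $V$, $L$ or the
quasimomentum. The sign $\lessapprox$ allows an additional factor
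$\delta^{-C\epsilon}$ with an absolute $C$. Traces and dimensions are
{\em divided by the volume of the cell}. Thus in this section, where the
cell is a square, $\|A\|_p^p=L^{-2}\Tr|A|^p$. The operator norm is
$\|\cdot\|$.

Let $\mathcal O\subset\R^2$ be a closed elliptic disc centred at zero, and
let $\omega$ be smooth with a positive definite Hessian near $\mathcal O$.
For $\vs=\pm1$ put $\omega_\vs(\eta)=\vs\omega(\vs\eta)$. Let $m$ be real,
smooth and supported in $\mathcal O$. For $V=V(t,y)$, $y\in\R^2$, we
define the unitary {\em one-way propagator} $U(t)$ on the functions of
$y$ with frequencies in $\mathcal O$ by
\begin{equation}\label{U}
i\dot U=\bigl(\omega_\vs(D)+\vs\, m(D)V(t,\cdot)m(D)\bigr)U,
\qquad U(0)=1 .
\end{equation}
Primes will refer to a second choice $\vs',m'$ with the same $\omega$.
By $V[f]$ we denote the operator with the Fourier matrix
$\hat V(t,\eta-\eta')f(\eta,\eta')$. If $f\in C_0^\infty$, then
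$\|V[f]\|\lesssim\delta$, as is seen by writing $f$ as a Fourier integral.

\begin{theorem}\label{core}
Let $f$ be smooth and supported in $\mathcal O\times\mathcal O$. If
$\vs=\vs'$, suppose $f(\eta,\eta)=0$. Then for every interval $I$ with
$|I|\le\delta^{-5/3}$
\[
\int_IU^*V[f]U'\,dt=A+B,\qquad
\|A\|_2^2+\|B\|_1\lessapprox\delta^{5/3}|I| .
\]
\end{theorem}

Until the end of the proof all times lie in $[0,\theta^{-2}]$. We begin
with a bound for the free evolution, which is proved in the Appendix. Let
$f$ be any bounded function on $\mathcal O\times\mathcal O$ which
vanishes unless $\eta$ lies in a square of side $q\ge\theta$. Then for
any square integrable $F$
\begin{equation}\label{free}
\begin{split}
&\Bigl\|\int_Ie^{it\omega_\vs(D)}F[f]e^{-it\omega_{\vs'}(D)}dt\Bigr\|_2^2\\
&\qquad\lesssim\sum_\kappa d(\kappa)\sup_\eta|f(\eta,\eta-\kappa)|^2
\int_I|\hat F(t,\kappa)|^2dt ,
\end{split}
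\end{equation}
where $d(\kappa)=1$ for $\vs\ne\vs'$ and $d(\kappa)=q/|\kappa|$ for
$\vs=\vs'$. The singularity at $\kappa=0$ means that the low frequencies
of $V$ cannot be treated as a perturbation. We will absorb them into the
phases of wave packets.\\

{\bf Wave packets.} Take a real $\chi\in C_0^\infty((-1,1)^2)$ with
$\sum_{j\in\Z^2}\chi(\cdot-j)^2=1$ and a number
$\ell\in[1/\theta,2/\theta]$ with $L/\ell$ an integer. Let $z=(c,y_0)$,
where $c\in\theta\Z^2$ is within $2\theta$ of $\mathcal O$ and
$y_0\in(\ell\Z/L\Z)^2$. The packet $g_z(t)$ has the coefficients
\[
(\ell/L)\,\chi\bigl((\vs\eta-c)/\theta\bigr)
e^{-i\eta\cdot y_0-it\omega_\vs(\eta)}
\]
in the basis $L^{-1}e^{i\eta\cdot y}$. The map
$W(t):\psi\mapsto(\int\overline{g_z}\psi)_z$ is a contraction into
$\ell^2$, and it is isometric on functions with frequencies in
$\mathcal O$. The number of the indices is comparable to $L^2$, so
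$L^{-2}\sum_z$ is comparable to the average $\av_z$. For either sign
$\vs$ the packet follows the ray
\[
y_z(t)=y_0+t\nabla\omega(c).
\]
Indeed, for smooth $f$ the $(z,z')$ entry of $WV[f]W'^*$ equals
$\int V\Gamma_{zz'}\,dy$, where $\Gamma_{zz'}$ has its frequencies in
$\vs'c'-\vs c+O(\theta)$. Poisson summation and integration by parts
give, for every $N$,
\begin{equation}\label{decay}
|\Gamma_{zz'}(t,y)|\lesssim\theta^2(1+\theta|y-y_z(t)|)^{-N}
(1+\theta|y-y_{z'}(t)|)^{-N},
\end{equation}
with distances taken on the torus.

Let $V_\flat$ be obtained from $V$ by a smooth Fourier cutoff in $y$,
equal to $1$ for $|\kappa|\le1/\varrho$ and to $0$ for
$|\kappa|\ge2/\varrho$. For a fixed constant $K$ put
\[
X_z(I)=\sup_{\varphi,u}\Bigl|\int_I\varphi(t)
\bigl[V_\flat(t,y_z(t)+u(t))-V_\flat(t,y_z(t))\bigr]dt\Bigr| ,
\]
where $|\varphi|+|I||\dot\varphi|\le1$ and $|u|+|I||\dot u|\le K\varrho$.
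The smoothing property of the X-ray transform gives (see the Appendix)
\begin{equation}\label{xray}
\av_zX_z(I)^2\lesssim\delta^2\varrho|I|\lessapprox\theta^2|I| .
\end{equation}
Let $\Phi(t)$ be the diagonal matrix with the entries
\[
\Phi_z(t)=\vs\,m(\vs c)^2\int_0^tV_\flat(s,y_z(s))\,ds ,
\]
and put $\Psi=e^{i\Phi}WU$. Then $\Psi$ is an isometry,
$U=W^*e^{-i\Phi}\Psi$ and
\begin{equation}\label{Psi}
i\dot\Psi=e^{i\Phi}Ye^{-i\Phi}\Psi,\qquad
Y=\vs WmVmW^*-\dot\Phi WW^* .
\end{equation}

\begin{lemma}\label{Ybound}
We have $\|\int_IY\,dt\|_2^2\lessapprox\theta^2|I|$.
\end{lemma}
{\bf Proof.} By (\ref{free}) the contribution of $V-V_\flat$ is
$\lesssim\delta^2\varrho|I|$. The remaining entries vanish unless
$|c-c'|\lesssim\theta$. Replacing both factors $m(D)$ by $m(\vs c)$
changes $Y$ by $O(\delta\theta)$ in the norm $\|\cdot\|_2$, which is
admissible. The entry is then a bounded multiple of
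\[
\int\Gamma(t,u)\bigl[V_\flat(t,y_z(t)+u)-V_\flat(t,y_z(t))\bigr]du,\qquad
\Gamma(t,u)=(\overline{g_z}g_{z'})(t,y_z(t)+u).
\]
Here $|\Gamma|\lesssim\theta^2$ and $|\partial_t\Gamma|\lesssim\theta^4$,
because
$\omega_\vs(\eta)-\omega_\vs(\eta')-\nabla\omega(c)\cdot(\eta-\eta')
=O(\theta^2)$ on the frequency supports. By (\ref{decay}) we may restrict
ourselves to $|u|\le\varrho$ and to $\lessapprox1$ indices $z'$ for each
$z$. The time integral of each such entry is $\lessapprox X_z(I)$, and
(\ref{xray}) applies. Q.E.D.\\

For a matrix function put
\[
[\Psi]=\sup_{t\ne t'}\|\Psi(t)-\Psi(t')\|_2\,|t-t'|^{-1/2}.
\]
We use Young's argument in the following form. Let $\|\Psi_i\|\lesssim1$
and $[\Psi_i]\le M$, $i=1,2$. Let $Z$ be an additive matrix function of
the dyadic subintervals $J$ of $I$, down to the generation $r$, with
$\|Z(J)\|_2\le\alpha|J|^{1/2}$. Denote by $t_J$ the left end of $J$ and by
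$S_j$ the sum of $\Psi_1(t_J)^*Z(J)\Psi_2(t_J)$ over the generation $j$.
Each term of $S_{j+1}-S_j$ contains one $Z(J)$ and one increment of some
$\Psi_i$. Since $\|XY\|_1\le\|X\|_2\|Y\|_2$, this gives
\begin{equation}\label{young}
\|S_r-S_0\|_1\lesssim r\alpha M|I| .
\end{equation}

\begin{lemma}\label{bilinear}
Let either $G=WV[f]W'^*$ with $f$ as in Theorem \ref{core} and
$\alpha=\delta$, or else $G=Y$, $\Phi'=\Phi$ and $\alpha=\theta$. Let
$\Psi_1(t),\Psi_2(t)$ be contractions into $\ell^2$ with $[\Psi_i]\le M$,
where $M\ge\theta$. Then
\[
\int_I\Psi_1^*e^{i\Phi}Ge^{-i\Phi'}\Psi_2\,dt=A+B,\qquad
\|A\|_2\lessapprox\alpha|I|^{1/2},\quad\|B\|_1\lessapprox\alpha M|I| .
\]
\end{lemma}
{\bf Proof.} Split $G$ into parts $G^q$, $q=\theta,2\theta,4\theta,\ldots$,
where $G^\theta$ contains the entries with $c=c'$ and the other $G^q$
those with $q/2\le|c-c'|<q$. There are $\lessapprox1$ parts, so we fix
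$q$. Divide $I$ into its longest dyadic subintervals $J$ with
$|J|\le1/(\theta q)$.

{\em One interval $J$.} Group the indices into cells $Q$ by requiring
that $c$ lie in a square of side $q$ and $y_z(t_J)$ in a square of side
comparable to $\varrho$. Write $Q\sim Q'$ if the squares of the first
kind are within $q$ of each other and those of the second kind within
$C\varrho$, with a large $C$. Each cell has boundedly many neighbours.
During $J$ the rays of an entry of $G^q$ move by $O(1/\theta)$ relative
to each other. So by (\ref{decay}) the entries outside the blocks
$G^q_{QQ'}$, $Q\sim Q'$, form a matrix with $\|\cdot\|_2=O(\delta^{100})$.
We include its contribution in $A$.

Choose $z(Q)\in Q$ and put $\Phi_Q=\Phi_{z(Q)}$, $\Phi'_Q=\Phi'_{z(Q)}$.
The integrand now equals $\tilde\Psi_1^*\tilde G\tilde\Psi_2$, where
\[
\tilde G=\bigoplus_{Q\sim Q'}e^{i(\Phi_Q-\Phi'_Q)}G^q_{QQ'},
\]
\[
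\tilde\Psi_1=\bigl(e^{-i(\Phi-\Phi_Q)}1_Q\Psi_1\bigr)_{Q\sim Q'},\qquad
\tilde\Psi_2=\bigl(e^{-i(\Phi'-\Phi'_Q)}1_{Q'}\Psi_2\bigr)_{Q\sim Q'} .
\]
If $z$ belongs to $Q$ or to a neighbour, the increment of $\Phi_z-\Phi_Q$
over $J'\subseteq J$ is $\lesssim X_z(J')+q\delta|J'|$, and the same holds
for $\Phi'$. Since $q\delta|J'|\lesssim\theta|J'|^{1/2}$, (\ref{xray})
shows that $[\tilde\Psi_i]\lessapprox M$ on $J$. Next we check that
\begin{equation}\label{blocks}
\Bigl\|\int_{J'}\tilde G\,dt\Bigr\|_2^2\lessapprox\alpha^2|J'|,
\qquad J'\subseteq J .
\end{equation}
For $G=Y$ the scalar phases cancel, and Lemma \ref{Ybound} applies. In
the other case (\ref{decay}) allows us to replace $V$, in the block
$(Q,Q')$, by its restriction to the tube
$|y-y_{z(Q)}(t)|\lesssim\varrho$. For a fixed square of the $c$'s these
tubes have bounded overlap. We include the scalar phase in the restricted
potential and apply (\ref{free}), with $\eta$ confined to a square of
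side $O(q)$.
\begin{itemize}
\item[(i)] Let $\vs=\vs'$. Then $|f|\lesssim|\kappa|\lesssim q$, so
$d(\kappa)|f|^2\lesssim q^2$. Each of the $O(q^{-2})$ squares contributes
$O(q^2\delta^2|J'|)$.
\item[(ii)] Let $\vs\ne\vs'$. Then the block depends only on the
frequencies of $V$ within $O(q)$ of $2\vs c$. We apply a smooth cutoff to
these frequencies before restricting to the tube. The cutoffs of
different squares have bounded overlap, so the total is
$O(\delta^2|J'|)$.
\end{itemize}
This proves (\ref{blocks}). Now use (\ref{young}) on $J$ with $2^r$
comparable to $\delta^{-10}$. Since $\|\tilde G\|_2\lesssim\delta$, the sum
$S_r$ differs from the integral by $O(\alpha M|J|)$ in the trace norm.
Hence, up to an error $\lessapprox\alpha M|J|$ in that norm, the integral
over $J$ is
\[
\Psi_1(t_J)^*Z(J)\Psi_2(t_J),
\]
where the entries of $Z(J)$ are those of $\int_J\tilde G\,dt$ multiplied
by numbers of modulus one.

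{\em The sum over $J$.} If there is more than one $J$, then $q>\theta$ and
$|J|\ge1/(2\theta q)$. Two rays with $|c-c'|\ge q/2$ separate at a speed
$\gtrsim q$. A given entry is therefore present in $\lessapprox1$ of the
matrices $Z(J)$. Extend $Z$ additively to unions $I'$ of the intervals
$J$. Then (\ref{blocks}) gives $\|Z(I')\|_2^2\lessapprox\alpha^2|I'|$. A
second application of (\ref{young}) replaces the sum over $J$ by
$\Psi_1(t_I)^*Z(I)\Psi_2(t_I)$, which we include in $A$. Q.E.D.\\

{\bf Proof of Theorem \ref{core}.} Let $M=\max\{\theta,[\Psi]\}$, which is
finite. Integrate (\ref{Psi}) over $I$ and use Lemma \ref{bilinear} with
$\Psi_1=1$, $\Psi_2=\Psi$. The increment $S=A+B$ of $\Psi$ has
$\|S\|\le2$, so
\[
\|S\|_2^2\le\|S\|_2\|A\|_2+2\|B\|_1\lessapprox\theta M|I| .
\]
Thus $M^2\lessapprox\theta M$, that is, $[\Psi]\lessapprox\theta$. Likewise
$[\Psi']\lessapprox\theta$. The first case of Lemma \ref{bilinear} now
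gives the required decomposition on $[0,\theta^{-2}]$, with
\[
\|A\|_2\lessapprox\delta|I|^{1/2},\qquad
\|B\|_1\lessapprox\delta\theta|I|=\delta^{5/3}|I| .
\]
By unitarity the origin of time is irrelevant. An interval longer than
$\theta^{-2}$ is divided into $O(\theta^2|I|)$ such pieces. This gives
$\|A\|_2+\|B\|_1\lessapprox\delta^{5/3}|I|$, which suffices because
$\delta^{5/3}|I|\le1$. Q.E.D.

\section{Form bounds}

The period cell is now a cube in $\R^3$, and $\tr=L^{-3}\Tr$. We put
\[
H=D^2-1,\qquad T=H+V ,
\]
and we use the notation $V[f]$ also for functions $f(p,p')$ of
three-dimensional momenta. Throughout, $\delta^{5/3}\le\sigma\le1$, and all
bounds are uniform in $\sigma$.

\begin{definition}
An operator is called {\em $\sigma$-small} if it equals $A+B+R$ with
\[
\|A\|_2^2+\|B\|_1\lessapprox\delta^{5/3},\qquad
\|R\|\lesssim\delta\sigma^{-1/2}.
\]
\end{definition}
Note that $\delta\sigma^{-1/2}\le\delta^{1/6}$. Removing the singular
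vectors of $A$ and $B$ with singular values above $1/6$, we see that a
$\sigma$-small operator has norm at most $1/2$ on a subspace of
codimension $\lessapprox\delta^{5/3}$. This will play the role of the
condition $b<1$ on the relative bound in \cite{veselic}.

The propagator (\ref{U}) belongs to the selfadjoint operator
\begin{equation}\label{h}
h=D_t+\omega_\vs(D_y)+\vs\,m(D_y)Vm(D_y),
\end{equation}
acting on functions of $(t,y)$ whose $y$-frequencies lie in $\mathcal O$.

\begin{prop}\label{oneway}
Let $f$ be as in Theorem \ref{core}, and let $w=|h|+\sigma$,
$w'=|h'|+\sigma$. Then $w^{-1/2}V[f]w'^{-1/2}$ is $\sigma$-small.
\end{prop}
{\bf Proof.} For $u=U^*\psi$ we have $\|\dot u\|=\|h\psi\|$. Divide $[0,L]$
into equal intervals of length $\ell_0\in[1/(2\sigma),1/\sigma]$. Let
$E_j$ be the averaging over their dyadic subintervals of length
$\ell_j=2^{-j}\ell_0$. Poincar\'e's inequality gives
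$U(1-E_j)U^*\le\ell_j^2w^2$. The left side is a projection and the square
root is operator monotone, so
\begin{equation}\label{poincare}
\|(1-E_j)u\|^2\le\ell_j\|w^{1/2}\psi\|^2 .
\end{equation}
Put $E_{-1}=0$, $\Delta_j=E_j-E_{j-1}$, and let $\|w^{1/2}\psi\|\le1$. By
(\ref{poincare}) and $\|u\|^2\le1/\sigma$, the values of $\Delta_ju$ on the
intervals $I$ of the generation $j$ satisfy
$\sum_I\|(\Delta_ju)_I\|^2\lesssim1$. Consequently
$\|(E_ju)_I\|\lesssim j+1$.

Let $F=U^*V[f]U'$ and take $\ell_r$ comparable to $\delta^{10}$. By
(\ref{poincare}) the difference $F-E_rFE_r$ contributes to $R$ only.
Further,
\[
E_rFE_r=\sum_{j=0}^r(\Delta_jFE_j+E_{j-1}F\Delta_j).
\]
With the weights attached, each term or its adjoint has the form
$\sum_IX_I^*Z_IY_I$. Here $Z_I$ is $\int_IF\,dt$ or its adjoint,
$\sum X_I^*X_I\lesssim1$ and $\|Y_I\|\lessapprox1$. Write $Z_I=A_I+B_I$ by
Theorem \ref{core}. Then
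\[
\Bigl\|\sum X_I^*A_IY_I\Bigr\|_2^2+\Bigl\|\sum X_I^*B_IY_I\Bigr\|_1
\lessapprox\frac1L\sum_I(\|A_I\|_2^2+\|B_I\|_1)\lessapprox\delta^{5/3}.
\]
Q.E.D.\\

We now cover the unit sphere by regions in which $H$ is a one-way
operator. Any three of the five vectors $n=(1,j,j^2)$, $0\le j\le4$, are
independent, so a unit vector is orthogonal to at most two of them. By
compactness there is $c_0>0$ such that any two unit vectors $p,p'$ satisfy
$|n\cdot p|,|n\cdot p'|\ge c_0$ for one of these $n$. The substitution
$t=n\cdot x$, $y=(x_2,x_3)$ preserves the period lattice, and the dual
variables are given by $p=\tau n+(0,\eta)$. In these variables
\[
|p|^2-1=|n|^2(\tau+\omega_+(\eta))(\tau+\omega_-(\eta))
\]
over an open elliptic disc, with $\omega$ as in Sect.~2. We choose
$\mathcal O$ inside this disc so that its interior contains the projection
of $\{|p|=1,\ |n\cdot p|\ge c_0\}$.

Take finitely many small balls $\mathcal B_a$ centred on the sphere and
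real functions $\chi_a,\tilde\chi_a\in C_0^\infty(\mathcal B_a)$, such that
$\tilde\chi_a\chi_a=\chi_a$ and $\chi_0=1-\sum\chi_a$ vanishes near the
sphere. If the balls are small enough, then for any two of them there is
a common $n$ such that on each of the doubled balls $\eta\in\mathcal O$ and
\begin{equation}\label{factor}
|p|^2-1=\vs\,\nu(p)^2(\tau+\omega_\vs(\eta)),
\end{equation}
with a sign $\vs$ and a smooth $\nu>0$ depending on the ball. We identify
functions of $p$ with Fourier multipliers and put
\[
T_a=H+\tilde\chi_aV\tilde\chi_a,\qquad w_a=|T_a|+\sigma .
\]
These operators do not depend on the choice of $n$.

\begin{prop}\label{caps}
Let $f\in C_0^\infty(\mathcal B_a\times\mathcal B_b)$ and $f(p,p)=0$. Then
$w_a^{-1/2}V[f]w_b^{-1/2}$ is $\sigma$-small.
\end{prop}
{\bf Proof.} Choose a common $n$. Let $\zeta\in C_0^\infty(2\mathcal B_a)$
be real and equal to $1$ on $\mathcal B_a$. Put
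\[
h_0=\tau+\omega_\vs(\eta),\qquad Z=\zeta\nu,\qquad M=\tilde\chi_a/\nu ,
\]
and let $m(\eta)$ be the restriction of $M$ to $h_0=0$. Then $M=m+h_0r$
with a bounded $r$. Define $h$ by (\ref{h}) and set $S=\vs rVM$,
$S_1=\vs mVr$. The operators $S$, $S_1$, $h_0S$ and $h-h_0$ are all
$O(\delta)$. Hence (\ref{factor}) gives
\[
\vs\zeta\nu^{-1}T_a=(h+h_0S+S_1h_0)Z=(1+S_1)h(1+S)Z+O(\delta^2).
\]
For $\tilde Z=(1+S)Z$ it follows that
$\|w\tilde Z\psi\|\lesssim\|w_a\psi\|$. As $\tilde Z$ is bounded,
interpolation yields
\begin{equation}\label{heinz}
\|w^{1/2}\tilde Zw_a^{-1/2}\|\lesssim1 .
\end{equation}
We make the same construction for $b$ and mark it by primes.

Let $f_1(\eta,\eta')$ be the restriction of $f/(\nu\nu')$ to $h_0(p)=0$,
$h_0'(p')=0$. It satisfies the conditions of Theorem \ref{core}, and
Taylor's formula in $\tau,\tau'$ gives
\[
V[f]=Z^*V[f_1]Z'+HV[f_2]+V[f_3]H,\qquad f_2,f_3\in C_0^\infty .
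\]
On a bounded set of momenta $w_a^{-1/2}H$ is bounded, because
$H=T_a+O(\delta)$. So the last two terms contribute
$O(\delta\sigma^{-1/2})$ in norm. Replacing $Z,Z'$ by
$\tilde Z,\tilde Z'$ in the first term costs $O(\delta^2/\sigma)$. Now
apply (\ref{heinz}) and Proposition \ref{oneway}. Q.E.D.\\

The next theorem says that the full operator $T$ almost conserves
momentum.

\begin{theorem}\label{momentum}
Let $P_\sigma$ be the spectral projection of $T$ for $[-\sigma,\sigma]$.
Then
\[
\sigma^{-2}\|P_\sigma[T,D_j]P_\sigma\|_2^2\lessapprox
\delta^{5/3}+\delta^2\sigma^{-1}\tr P_\sigma,\qquad j=1,2,3 .
\]
\end{theorem}
{\bf Proof.} Let $\psi=P_\sigma\psi$. Then
$\|H\psi\|\le(\sigma+\delta)\|\psi\|$, hence
\begin{equation}\label{offshell}
\|(1+|D|)\chi_0\psi\|\lesssim\sigma^{1/2}\|\psi\| .
\end{equation}
We have
\[
T_a\chi_a=\chi_aT+\sum_bV[f_{ab}]\chi_b+O(\delta)\chi_0,
\]
\[
f_{ab}(p,p')=\bigl(\tilde\chi_a(p)\chi_a(p')-\chi_a(p)\bigr)\tilde\chi_b(p'),
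\]
and $f_{ab}$ vanishes on the diagonal. Put
$X\psi=\sigma^{-1/2}(w_a^{1/2}\chi_a\psi)_a$. From
$\|w_a^{1/2}\phi\|\le\|w_a^{-1/2}T_a\phi\|+\sigma^{1/2}\|\phi\|$ we obtain
\[
\|X\psi\|\le C\|\psi\|+\|KX\psi\|,\qquad
K=\bigl(w_a^{-1/2}V[f_{ab}]w_b^{-1/2}\bigr)_{a,b}.
\]
By Proposition \ref{caps} the operator $K$ is $\sigma$-small. So there is
a projection $P\le P_\sigma$ with
\[
\tr(P_\sigma-P)\lessapprox\delta^{5/3},\qquad\|XP\|\le2C .
\]
The operator $\sigma^{-1}P_\sigma[T,D_j]P_\sigma$ has norm at most
$2\|D_jP_\sigma\|\lesssim1$. It is therefore enough to estimate
$S=\sigma^{-1}P[V,D_j]P$. Insert $1=\chi_0+\sum\tilde\chi_a\chi_a$ on both
sides of the commutator. By (\ref{offshell}) the terms with $\chi_0$ are
$O(\delta\sigma^{-1/2})$. The rest is $PX^*K_jXP$, where $K_j$ is formed
like $K$ from the functions $\tilde\chi_a(p)(p_j'-p_j)\tilde\chi_b(p')$.
Thus $S=A+B+R$ is $\sigma$-small, with $R=PRP$. The assertion follows from
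\[
\|S\|_2^2\le\|S\|_2\bigl(\|A\|_2+\|R\|(\tr P)^{1/2}\bigr)+\|S\|\|B\|_1 .
\]
Q.E.D.

\section{Eigenvalue bounds}

Let $N_{V,L}(E)$ be the number of the Dirichlet eigenvalues $\le E$ of
$-\Delta+V$ in the cube $Q_L=(-L/2,L/2)^3$, divided by $L^3$. Let
$\overline V$ be the mean of $V$ over the cube, and put
$N_0(E)=E^{3/2}/(6\pi^2)$.

We will use the standard fact that the boundary has no influence on a
smoothed count. If $V$ is defined on $\R^3$ and $f$ is continuous and
vanishes for large arguments, then
\begin{equation}\label{boundary}
\int f\,dN_{V,L}-L^{-3}\Tr\bigl(1_{Q_L}f(-\Delta+V)\bigr)\to0,
\qquad L\to\infty,
\end{equation}
uniformly for $V$ in a bounded subset of $L^\infty$. For
$f(\lambda)=e^{-t\lambda}$ the difference is $O(1/L)$ by the Feynman--Kac
formula. The general case follows by approximating $e^\lambda f(\lambda)$
uniformly by polynomials in $e^{-\lambda}$.

\begin{theorem}\label{upper}
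For $\gamma<5/3$ and $0<\delta\le1/4$ there are constants $C_\gamma$ and
$L_0(\delta,\gamma)$ such that
\[
|N_{V,L}(E)-N_0(E-\overline V)|\le C_\gamma\,\delta^\gamma E^{3/2},
\]
whenever $E>0$, $\|V\|_\infty\le\delta E$ and $LE^{1/2}\ge L_0$.
\end{theorem}
{\bf Proof.} By (\ref{weyl}) and Weyl's law only small $\delta$ matter.
After a shift and a scaling, which change $\delta$ by a bounded factor,
we may assume $\overline V=0$ and $E=1$. Extend $V$ periodically. In this
proof $\tr$ includes the average over the quasimomentum $k$, so it is the
trace per unit volume in $\R^3$. Theorem \ref{momentum} remains true.

{\em A sum rule.} On periodic functions $D=-i\nabla+k$. For a real
$g\in C_0^\infty(\R)$ the function $\Tr(g(T)D_j)$ is smooth and periodic
in $k$, so its derivative in $k_j$ has zero mean. Since
$\partial T/\partial k_j=2D_j$, summation over $j$ gives
\[
\frac32\tr g(T)+\iint\frac{g(\lambda)-g(\mu)}{\lambda-\mu}\,
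d\pi(\lambda,\mu)=0 .
\]
Here $d\pi=\sum_j\tr(dP(\lambda)D_j\,dP(\mu)D_j)$ is positive and
symmetric, $dP$ being the spectral measure of $T$. On the other hand,
$\iint g'(\lambda)d\pi=\tr(g'(T)D^2)$ and $D^2=1+T-V$. Hence
\begin{equation}\label{sumrule}
\tr\varphi(T)=\tr(g'(T)V)+\iint\mathcal E\,d\pi ,
\end{equation}
where
\[
\varphi=(1+\lambda)g'+\frac32g,\qquad
\mathcal E=\frac{g'(\lambda)+g'(\mu)}2-\frac{g(\lambda)-g(\mu)}{\lambda-\mu}.
\]
Put $\Lambda=1+\sup\sigma^{-1}\tr P_\sigma$, the supremum being over
$\delta^{5/3}\le\sigma\le1$. Suppose that $g$ is supported in
$[-\sigma,\sigma]$, where $\delta^{5/3}\le\sigma\le1/2$, and that
$|g^{(l)}|\lesssim\sigma^{1-l}$ for each $l$. We claim
\begin{equation}\label{step}
|\tr\varphi(T)|\lessapprox\delta^{5/3}+\delta^2\Lambda .
\end{equation}
Indeed, $\tr(g'(H)V)=0$ because $\overline V=0$. The operator
$g'(T)-g'(H)$ has norm $O(\delta/\sigma)$ by Duhamel's formula, and its
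mean rank is $O(\sigma\Lambda)$. So the first term in (\ref{sumrule}) is
$O(\delta^2\Lambda)$. The function $\mathcal E$ vanishes unless $|\lambda|$
or $|\mu|$ is at most $\sigma$, and the error bound of the trapezoidal
rule gives
\[
|\mathcal E|\lesssim(\lambda-\mu)^2/\max\{\sigma,|\lambda|,|\mu|\}^2 .
\]
Each dyadic range of this maximum up to $1$ is estimated by Theorem
\ref{momentum}. The remaining part is
$\lesssim\sum_j\|(1+|T|)^{-1}[V,D_j]P_1\|_2^2\lesssim\delta^2$. This proves
(\ref{step}).

{\em Smoothed steps.} Fix a smooth non-increasing $\vartheta$, equal to
$1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Put
\[
f_{\sigma,e}(\lambda)=\vartheta((\lambda-e)/\sigma),\qquad
|e|\le3\sigma,\quad\delta^{5/3}\le\sigma\le1/16 .
\]
By continuity there is $e'$ with $|e'|\le6\sigma$ such that
$\varphi=f_{\sigma,e}-f_{2\sigma,e'}$ has $\tr\varphi(H)=0$. The density of
states of $H$ is a multiple of $(1+\lambda)^{1/2}$. Therefore
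\[
g(\lambda)=(1+\lambda)^{-3/2}\int_{-1}^\lambda\varphi(\mu)(1+\mu)^{1/2}d\mu
\]
is supported in $[-8\sigma,8\sigma]$, and (\ref{step}) applies to
$\varphi$. After $\lessapprox1$ doublings we reach a step $f$ of width
comparable to $1$. For this one the rank argument above gives
\[
\tr f(T)-\tr f(H)=\int_0^1\tr\bigl(f'(H+sV)V\bigr)ds=O(\delta^2).
\]
Altogether,
\begin{equation}\label{smoothed}
|\tr f_{\sigma,e}(T)-\tr f_{\sigma,e}(H)|\lessapprox
\delta^{5/3}+\delta^2\Lambda .
\end{equation}
Now $1_{[-\sigma,\sigma]}\le f_{\sigma,2\sigma}-f_{\sigma,-2\sigma}$, and
$\tr P_1\lesssim1$. So (\ref{smoothed}) implies
$\Lambda\lessapprox1+\delta^{1/3}\Lambda$, and $\Lambda\lessapprox1$ if
$\epsilon$ is small. Finally take $\sigma=\delta^{5/3}$ and use
$f_{\sigma,-\sigma}\le1_{(-\infty,0]}\le f_{\sigma,\sigma}$ together with
(\ref{boundary}). As $\epsilon$ is arbitrary, the theorem follows. Q.E.D.\\

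\begin{cor}
For $\delta\le1/4$ and $k\ge k_0(\delta,\gamma)$ the bound (\ref{main})
holds. If instead $\mu_k$ are the Dirichlet eigenvalues of
$-\Delta u=\mu(1+b)u$ with $\|b\|_\infty\le\delta$, then
\[
|(1+\overline b)\mu_k-\lambda_k|\le C_\gamma\,\delta^\gamma\lambda_k,
\qquad\gamma<5/3 .
\]
\end{cor}
{\bf Proof.} We may take $\delta$ small and $\gamma\ge1$. By Weyl's law
$kL^{-3}=N_0(\lambda_k)(1+o(1))$, $k\to\infty$. Put
$E_\pm=\overline V+\lambda_k(1\pm C\delta^\gamma)$. For large $C$ and $k$,
Theorem \ref{upper} gives $N_{V,L}(E_-)<kL^{-3}<N_{V,L}(E_+)$, that is,
$E_-<\mu_k\le E_+$. In the second problem the number of the eigenvalues
$\le E$ is $L^3N_{-Eb,L}(E)$ by the minimax principle, and the same
argument applies. Q.E.D.\\

We say that a bounded $V$ on $\R^3$ {\em has a density of states}, if the
measures $dN_{V,L}$ converge vaguely to some $dN_V$ and the means over
$Q_L$ converge to some $\overline V$. This is the case for periodic and
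almost periodic potentials and, almost surely, for ergodic ones.

\begin{cor}\label{highenergy}
Let $V$ be bounded on $\R^3$ and $\epsilon>0$. (i) If $V$ has a density of
states, then (\ref{twoterm}) holds. (ii) In any case, a spectral gap of
$-\Delta+V$ which contains $E$ has length $O(E^{-2/3+\epsilon})$,
$E\to\infty$. The constants depend only on $\epsilon$ and $\|V\|_\infty$.
\end{cor}
{\bf Proof.} For (i) take $\delta=\|V\|_\infty/E$ and let $L\to\infty$. For
(ii) pass to a sequence of cubes along which both limits exist. The limit
measure satisfies (\ref{twoterm}), and by (\ref{boundary}) it vanishes on
every gap. The two main terms of (\ref{twoterm}) have a derivative
comparable to $E^{1/2}$, which gives the assertion. Q.E.D.

\section{Construction of potentials}

We show that the density of states can almost jump by $\delta^{5/3}$.

\begin{theorem}\label{lower}
Let $\gamma>5/3$ and $K>0$. There are arbitrarily small $\delta$, numbers
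$\Delta\in[\delta^\gamma,\delta]$ and real periodic trigonometric
polynomials $V$ with $\|V\|_\infty\le\delta$, $\overline V=0$ and
\[
N_V(1+2\Delta)-N_V(1-2\Delta)\ge K\Delta .
\]
In particular, Theorem \ref{upper} and (\ref{main}) are false for
$\gamma>5/3$.
\end{theorem}
{\bf Proof.} We work in $L^2(\R^3)$ with Cartesian coordinates $x=(t,y)$,
and again $H=D^2-1$. Fix an even integer $\beta\ge1000$ and let the integer
$\lambda$ tend to infinity. All constants may depend on $\beta$ only. Put
\[
\theta=\lambda^{-\beta},\qquad\delta=\theta^{3/2},\qquad
\Omega=\lambda^{20}\theta^2,\qquad M=\lambda^{-21}\theta^{-1},
\]
\[
b=\lambda^{-40}\theta^{5/2},\qquad\sigma=b/\lambda,\qquad
\nu=\lambda^3\theta^2,\qquad
\Delta=\lambda^{-44}b=\delta^{5/3+56/\beta}.
\]
The period will be $2\pi\theta^{-10}$. Errors $O(\theta^5)$ are called
negligible. We will construct $\gtrsim\lambda\Delta$ approximate null
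vectors of $H+V$ per unit volume, each with an error
$O(\Delta/\lambda)$.\\

{\em Step 1. Wave guides.} The Rudin--Shapiro signs $\epsilon_l=\pm1$
satisfy $|\sum_{l<M}\epsilon_le^{ils}|\lesssim M^{1/2}$ for all $M$ and
$s$, see \cite{rudin}. Hence
\[
V_1=-\lambda^2\theta^2\sum_{i=1}^2\sum_{l=0}^{M-1}
\epsilon_l\cos(\theta y_i-l\Omega t)
\]
has $\|V_1\|_\infty=o(\delta)$. Let $j\in\{0,\ldots,M-1\}^2$ and
$v=\lambda^{20}\theta j$, so that $|v|\le2/\lambda$. Choose $y^0$ with
$e^{i\theta y^0_1}=\epsilon_{j_1}$, $e^{i\theta y^0_2}=\epsilon_{j_2}$, and
introduce
\[
s=\Omega t,\qquad X=\lambda^{1/2}\theta(y-y^0-vt),\qquad
k=\kappa(1,v),\quad\kappa\in[1/2,2].
\]
A direct computation gives
\[
e^{-ik\cdot x}(H+V_1)e^{ik\cdot x}
=|k|^2-1-2\lambda^2\theta^2+\lambda\theta^2\mathcal L ,
\]
\[
\begin{split}
\mathcal L={}&2\kappa\lambda^{19}D_s+D_X^2
+(\lambda^{39/2}\theta D_s-v\cdot D_X)^2\\
&+\lambda\sum_i\bigl(1-\cos(\lambda^{-1/2}X_i)\bigr)
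+\lambda\sum_{0<|m|<M}e^{ims}f_m(X),
\end{split}
\]
where the $f_m$ and all their derivatives are uniformly bounded.

For $u=\sum_{|m|\lesssim M}e^{ims}u_m(X)$ we write $u=O_*(a)$, if in each
Schwartz seminorm
\begin{equation}\label{class}
u_0=O(a),\qquad u_m=O(a\lambda^{-17}/|m|),\quad m\ne0 .
\end{equation}
Let $\phi_0>0$ be the normalised ground state of $D_X^2+|X|^2/2$ and $e_0$
its eigenvalue. Let $\mathcal L_0$ act as $D_X^2+|X|^2/2-e_0$ on the mode
$m=0$ and as $2\kappa\lambda^{19}m$ on the other modes. Denote by
$\mathcal G$ its reduced inverse and by $\langle u\rangle$ the coefficient
of $\phi_0$ in $u_0$. Put $\mathcal P=\mathcal L-e_0-\mathcal L_0$. If
$u=O_*(a)$, then the zero mode of $\mathcal Pu$ is $O(a/\lambda)$ and the
other modes are $O(\lambda a)$. Thus $\mathcal G\mathcal Pu=O_*(a/\lambda)$.
It follows that the iteration
\[
u\mapsto\phi_0-\mathcal G(\mathcal P-e)u,\qquad e=\langle\mathcal Pu\rangle,
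\]
started at $\phi_0$, gains a factor $1/\lambda$ at each step. After a
number of steps depending on $\beta$ we have $u=\phi_0+O_*(1/\lambda)$,
$e=O(1/\lambda)$ and, up to a negligible error,
\begin{equation}\label{u}
(\mathcal L-e_0-e)u=0 .
\end{equation}
By the symmetry of $\mathcal L$ we may take $e$ real. In the same way the
iteration
\[
\tilde u\mapsto\mathcal G\bigl(cu-\overline u-(\mathcal P-e)\tilde u\bigr),
\qquad c=1+\langle(\mathcal P-e)\tilde u\rangle,
\]
gives $\tilde u=O_*(1)$, $c=1+O(1/\lambda)$ and, up to a negligible error,
\begin{equation}\label{utilde}
(\mathcal L-e_0-e)\tilde u=cu-\overline u .
\end{equation}
Since $e$ is continuous in $\kappa$, we can choose $\kappa$ so that
\[
|k|^2-1-2\lambda^2\theta^2+\lambda\theta^2(e_0+e)=0 .
\]
We then round $k$ to $\theta^{10}\Z^3$ and smoothly cut off the
$X$-frequencies of $\phi_0,u,\tilde u$ at $\lambda^{1/2}$. Both changes are
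negligible. Write $k_j,c_j$ for the resulting $k,c$. We have
$|k_j|=1+O(\lambda^2\theta^2)$, and $|k_j-k_n|$ is comparable to
$\lambda^{20}\theta|j-n|$.\\

{\em Step 2. Gratings.} With independent random signs $r_j=\pm1$ put
\[
V=V_1+V_2,\qquad V_2=\sum_jr_jW_j,\qquad
W_j=2b\sin(\sigma t)\re\bigl(c_j^{-1}e^{2ik_j\cdot x}\bigr).
\]
Clearly $\overline V=0$. Hoeffding's inequality, applied on a net of
polynomial size in $\lambda$, shows that
$\|V_2\|_\infty\lesssim\lambda bM=o(\delta)$ with probability tending to one.

Fix $j$ and let $\zeta^2=ir_j$. The function
\[
\phi=\zeta g,\qquad g(t)=\exp\bigl(\lambda(\cos\sigma t-1)/(2\kappa)\bigr),
\]
solves
\begin{equation}\label{zeromode}
-2i\kappa\phi'+r_jb\sin(\sigma t)\overline\phi=0 .
\end{equation}
The function $g$ consists of bumps of width $\lambda^{-1/2}/\sigma$ at the
points $t^0\in(2\pi/\sigma)\Z$. We keep one bump, by a smooth cutoff to
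$|t-t^0|\le1/\sigma$, and then cut off its frequencies at $b$. The errors
are negligible. We normalise $g$ so that
\[
\psi^0=e^{ik\cdot x}g(t)\phi_0(X)
\]
has norm one, and we define
\[
\psi=2\re\bigl(e^{ik\cdot x}(\phi u+\tilde\phi\tilde u)\bigr),\qquad
\tilde\phi=\frac{r_jb\sin(\sigma t)}{c_j\lambda\theta^2}\,\overline\phi .
\]
By (\ref{u}), (\ref{utilde}) and (\ref{zeromode}) the leading terms of
$(H+V_1+r_jW_j)\psi$ cancel. What is left consists of a third harmonic
$F_3=O(b)$, with frequencies near $\pm3k$, and of terms containing
$\phi'\partial_tu$, $\phi''$, $b\tilde\phi$ or derivatives of $\tilde\phi$.
The latter terms are $O(b\theta^{1/2})$. Indeed, $\partial_t$ costs a
factor $O(\theta)$ on $u,\tilde u$ and a factor $O(b)$ on
$\phi,\tilde\phi$, while $b\theta^{-2}\le\theta^{1/2}$. Thus
\begin{equation}\label{residual}
(H+V)\psi=F+O(b\theta^{1/2}),\qquad F=F_3+\sum_{n\ne j}r_nW_n\psi .
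\end{equation}

{\em Step 3. Relative bounds.} Put $w=|H|+\nu$. Let $\Pi$ be the spectral
projection of $H$ for $[-\nu,\nu]$, and let $G=(1-\Pi)H^{-1}$. We correct
$\psi$ to
\[
\psi^\sharp=\psi-G\sum_{l<2\beta}(-VG)^lF .
\]
Then
\begin{equation}\label{corrected}
(H+V)\psi^\sharp=\Pi\sum_{l<2\beta}(-VG)^lF+(VG)^{2\beta}F
+O(b\theta^{1/2}).
\end{equation}
All momenta which occur here are within $O(1/\lambda)$ of boundedly many
odd multiples of ${\bf e}=(1,0,0)$. We restrict our operators to the
$1/10$-neighbourhood of these multiples. For $p$ in this set
\begin{equation}\label{sums}
\sum_{|m|\lesssim M}\frac1{w(p+m\Omega{\bf e})}\lesssim\frac1\nu,\qquad
\sum_n\frac1{w(p\pm2k_n)}\lesssim\theta^{-3}.
\end{equation}
In the first sum the values of $H$ are monotone in $m$ with spacing
comparable to $\Omega=\lambda^{17}\nu$. For the second sum note that
$|p\pm2k_n|^2=|p|^2+4\pm4p\cdot k_n/|k_n|+O(\nu)$. The unit vectors
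$k_n/|k_n|$ are $\theta$-separated, so a comparison of areas shows that
$O((a+\theta)\theta^{-2})$ of them lie in any slab of width $a$. The sum is
therefore $\lesssim(\nu\theta)^{-1}+\theta^{-2}\log\lambda$.

The Fourier coefficients of $V_1$ are $O(\nu/\lambda)$. So the first bound
in (\ref{sums}) and Schur's test with the function $w^{-1/2}$ give the
first of the estimates
\begin{equation}\label{relative}
\|w^{-1/2}V_1w^{-1/2}\|\lesssim\lambda^{-1},\qquad
\|w^{-1/2}V_2w^{-1/2}\|\lesssim\lambda^{-40}.
\end{equation}
The second holds with probability tending to one. It suffices to check it
for one quasimomentum, since a shift of $p$ by $O(\theta^{10})$ changes $w$
by a bounded factor. The Hermitian matrices $B_n=w^{-1/2}W_nw^{-1/2}$ then
have an order $N$ polynomial in $\lambda$. Each is a sum of four weighted
shifts, so by (\ref{sums})
\[
\Bigl\|\sum B_n^2\Bigr\|\lesssim b^2\nu^{-1}\theta^{-3}=\lambda^{-83}.
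\]
Now use the inequality
${\bf P}(\|\sum r_nB_n\|\ge a)\le2N\exp(-a^2/(2\|\sum B_n^2\|))$ from
\cite{tropp}, Th.~4.1, with $a=\lambda^{-40}$.\\

{\em Step 4. The effect of one foreign grating.} Let $n\ne j$ and
$d=|k_n-k|$. We claim that, for $l<2\beta$,
\begin{equation}\label{single}
\|w^{-1/2}W_n\psi\|^2\lesssim\lambda^{1/2}b^2d^{-2},\qquad
\|\Pi(V_1G)^lW_n\psi\|^2\lesssim\lambda^{-16}\nu^2b^2d^{-4}.
\end{equation}
The parts of $W_n\psi$ with momenta near $\pm3{\bf e}$ satisfy the first
bound trivially and do not contribute to the second. By complex
conjugation it remains to consider the part $f$ with momenta near
$k'=k-2k_n$. We write these as
\[
p=k'+(\rho+m\Omega-v\cdot\eta,\ \eta),\qquad\eta=\lambda^{1/2}\theta\xi,
\]
where $|\rho|\le2b$, $|m|\lesssim M$ and $|\xi|\le2\lambda^{1/2}$.
Multiplication by $V_1$ preserves $\rho$, changes $m$, and shifts $\xi$ by
one of four vectors of length $\lambda^{-1/2}$. Normalise the Fourier
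transform $\hat f_m(\rho,\xi)$ to be isometric, and put
\[
\tn f\tn=\Bigl\|\sup_\xi\sum_m|\hat f_m(\rho,\xi)|\Bigr\|_{L^2(d\rho)} .
\]
Then $\|f\|\lesssim a^{1/2}\tn f\tn$, if for each $\rho$ the support in
$\xi$ has area at most $a$. By (\ref{sums}) the operator $w^{-1}V_1$ is
$O(1/\lambda)$ in this norm.

We have $|k'|^2-1=2d^2+O(\nu)$, and $k$ is orthogonal to
$(-v\cdot\eta,\eta)$ up to a negligible error. Hence for $m=0$
\[
|p|^2-1=2d^2+O(d\lambda\theta+\nu)\ge d^2 .
\]
So $w\gtrsim d^2$ unless $|m|\gtrsim d^2/\Omega$. For the latter $m$ the
coefficients in (\ref{class}) are
$O(\lambda^{-17}\Omega d^{-2})=O(\nu d^{-2})$, and we use (\ref{sums}).
Together this gives
\[
\tn w^{-1}f\tn\lesssim bd^{-2},\qquad
\tn\Pi(V_1G)^lf\tn\lesssim\nu bd^{-2}.
\]
Since $\|f\|\lesssim b$, the first bound in (\ref{single}) follows. For
the second we estimate the support. If $||p|^2-1|\le\nu$, then the value of
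\[
(1-|k'_\perp+\eta|^2)^{1/2}-v\cdot\eta
\]
lies within $O(\nu)$ of a coset of $\Omega\Z$ determined by $\rho$. Here
$\perp$ denotes the $y$-component. On the disc $|\eta|\le2\lambda\theta$
this function has the gradient $2(k_n-k)_\perp+o(d)$, whose length is
comparable to $d$. As $d\lambda\theta\ge\Omega$, the condition holds on a
fraction $O(\nu/\Omega)=O(\lambda^{-17})$ of the disc. Thus we can take
$a=O(\lambda^{-16})$, and (\ref{single}) is proved.\\

{\em Step 5. Counting.} The function $\psi$ does not depend on the signs
$r_n$, $n\ne j$. Summing (\ref{single}) over $n$ we get, for the
expectations,
\begin{equation}\label{means}
{\bf E}\|w^{-1/2}F\|^2\lesssim\lambda^{-39}b^2\theta^{-2},\qquad
{\bf E}\|\Pi(V_1G)^lF\|^2\lesssim\lambda^{-90}b^2 .
\end{equation}
Our functions are labelled by $(j,y^0,t^0)$. The number of the labels per
unit volume is
\[
M^2\theta^2\sigma/(2\pi)^3=\lambda\Delta/(2\pi)^3 .
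\]
By Markov's inequality we can fix the signs so that
$\|V\|_\infty\le\delta$ and (\ref{relative}) hold, and so that for at least
half of the labels in a period the bounds (\ref{means}) hold without
${\bf E}$.

Consider (\ref{corrected}) for such a label. In the sum, the terms without
$V_2$ are $O(\lambda^{-45}b)$. By (\ref{relative}) those containing $V_2$
are
\[
\lesssim\nu^{1/2}\lambda^{-40}\|w^{-1/2}F\|\lesssim\lambda^{-58}b .
\]
Also $\|(VG)^{2\beta}F\|\lesssim\lambda^{-2\beta}b/\theta=b\theta$ and
$\|\psi^\sharp-\psi\|\lesssim\nu^{-1/2}b/\theta=o(1)$. So
\[
\|(H+V)\psi^\sharp\|\lesssim\Delta/\lambda,\qquad\|\psi^\sharp\|\lesssim1,
\qquad|(\psi^\sharp,\psi^0)|=1+o(1).
\]
For the spectral projection $P$ of $H+V$ for $[-\Delta,\Delta]$ this
implies $\|P\psi^0\|\gtrsim1$.

The functions $\psi^0$ with different $j$ have disjoint frequency
supports. Those with the same $j$ are rapidly decreasing bumps whose
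distances exceed their widths by a factor $\gtrsim\lambda^{1/2}$. Hence
the sum of the projections onto all $\psi^0$ is a periodic operator of
norm at most $2$. The trace of $P$ per unit volume is therefore at least
half the sum of $\|P\psi^0\|^2$ per unit volume, which is
$\gtrsim\lambda\Delta$. It remains to take $\beta$ large and then
$\lambda$ large.

For the last assertion note that $N_0$ increases by only $O(\Delta)$ on
the same interval. So in a large cube there are eigenvalues $\mu_k,\mu_l$
in this interval with $\lambda_l-\lambda_k\gtrsim K\Delta$. Q.E.D.\\

\begin{cor}
There is a potential with $\|V\|_\infty\le1$ and $\overline V=0$ which has
a density of states, and for which the remainder in (\ref{twoterm}) is not
$O(E^{-1/6-\epsilon})$ for any $\epsilon>0$.
\end{cor}
{\bf Proof.} Take $\delta_i\to0$, $\Delta_i$ and $V^{(i)}$ from Theorem
\ref{lower} with $\gamma=5/3+1/i$, $K=4^i$, and put $E_i=1/\delta_i$.
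Divide $\R^3$ into wedges around one axis, the $i$-th of which fills the
fraction $2^{-i}$ of each cube $Q_L$. In the $i$-th wedge let
$V(x)=E_iV^{(i)}(E_i^{1/2}x)$. By the argument for (\ref{boundary}), $V$
has a density of states, equal to the weighted sum of those of the
periodic pieces. Therefore $N_V$ increases by at least
$2^iE_i^{3/2}\Delta_i$ between the points $E_i(1\pm2\Delta_i)$, whereas
$N_0$ increases by $O(E_i^{3/2}\Delta_i)$. For large $i$ the remainder at
one of these points exceeds $E_i^{-1/6-1/i}$. Q.E.D.

\begin{remark}
The potentials in Theorem \ref{lower} are smooth and periodic, so each of
them has the complete expansion of \cite{ps}. The theorem shows that the
bound $O(E^{-1/2})$ for the third term is not uniform over such potentials
with a given supremum norm.
\end{remark}

\section{Appendix}

Both proofs use the Plancherel--P\'olya inequality. If a measure $\mu$ on
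$\R$ gives the mass at most $a/|I|$ to every interval of length $1/|I|$,
then
\begin{equation}\label{sieve}
\int\Bigl|\int_Ie^{ist}F(t)\,dt\Bigr|^2d\mu(s)\lesssim a\int_I|F|^2dt .
\end{equation}
To see this, centre $I$ at zero, estimate the supremum of the integrand on
each interval of length $1/|I|$ by Sobolev's inequality, and sum by
Plancherel's theorem.\\

{\bf Proof of (\ref{free}).} The entry with the indices
$\eta,\eta-\kappa$ is
\[
f(\eta,\eta-\kappa)\int_Ie^{its(\eta)}\hat F(t,\kappa)\,dt,\qquad
s(\eta)=\omega_\vs(\eta)-\omega_{\vs'}(\eta-\kappa).
\]
Consider the set on which $s$ lies in an interval of length $1/|I|$. If
$\vs\ne\vs'$, then $\vs s$ is uniformly convex with its minimum at
$\eta=\kappa/2$. In two dimensions this implies that the set has area
$O(1/|I|)$. If $\vs=\vs'$, then the derivative of $\vs s$ in the direction
of $\kappa$ is $\gtrsim|\kappa|$. The part of the set in a square of side
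$q$ then has area $O(q/(|\kappa||I|))$. Since $1/|I|\ge\theta^2$ and $L$ is
large, the same bounds hold for the number of the lattice points divided
by $L^2$. Apply (\ref{sieve}) for each $\kappa$ and sum.\\

{\bf Proof of (\ref{xray}).} For a multi-index $\alpha\ne0$ and
$I'\subseteq I$ put
\[
P_z^\alpha(I')=\int_{I'}\partial_y^\alpha V_\flat(t,y_z(t))\,dt .
\]
The frequencies of $V_\flat$ are smaller than $\pi/\ell$, so Parseval's
identity on the lattice of the points $y_0$ gives
\[
\av_z|P^\alpha_z(I')|^2=\sum_\kappa|\kappa^\alpha|^2\av_c
\Bigl|\int_{I'}e^{it\kappa\cdot\nabla\omega(c)}
\hat V_\flat(t,\kappa)\,dt\Bigr|^2 .
\]
The map $\nabla\omega$ is bi-Lipschitz. So the fraction of the $c$ for
which $\kappa\cdot\nabla\omega(c)$ lies in an interval of length $1/|I|$
is $\lesssim\theta+1/(|\kappa||I|)\lesssim1/(|\kappa||I|)$. By
(\ref{sieve}),
\[
\av_z|P^\alpha_z(I')|^2\lesssim(2/\varrho)^{2|\alpha|-1}\delta^2|I|,
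\]
uniformly in $\alpha$. Now expand $V_\flat(t,y_z+u)-V_\flat(t,y_z)$ in its
Taylor series and integrate each term by parts in $t$. This gives
\[
X_z(I)\lesssim\sum_{\alpha\ne0}
\frac{(1+|\alpha|)(K\varrho)^{|\alpha|}}{\alpha!}
\Bigl(|P_z^\alpha(I)|+\frac1{|I|}\int_I|P_z^\alpha([t_I,t])|\,dt\Bigr).
\]
Minkowski's inequality and the convergence of
$\sum(1+|\alpha|)(2K)^{|\alpha|}/\alpha!$ yield (\ref{xray}).

\begin{thebibliography}{99}

\bibitem{cwikel} Cwikel, M., Weak type estimates for singular values and
the number of bound states of Schr\"odinger operators, Ann.~of Math.
{\bf 106} (1977) 93--100.

\bibitem{flls} Frank, R.L., Lewin, M., Lieb, E.H., Seiringer, R., A
positive density analogue of the Lieb--Thirring inequality, Duke Math.~J.
{\bf 162} (2013) 435--495.

\bibitem{harrell} Harrell, E.M., Stubbe, J., Trace identities for
commutators, with applications to the distribution of eigenvalues,
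Trans.~Amer.~Math.~Soc. {\bf 363} (2011) 6385--6405.

\bibitem{helffer} Helffer, B., Mohamed, A., Asymptotic of the density of
states for the Schr\"odinger operator with periodic electric potential,
Duke Math.~J. {\bf 92} (1998) 1--60.

\bibitem{hks} Hislop, P.D., Klopp, F., Schenker, J.H., Continuity with
respect to disorder of the integrated density of states, Illinois
J.~Math. {\bf 49} (2005) 893--904.

\bibitem{hislopmarx} Hislop, P.D., Marx, C.A., Dependence of the density
of states outer measure on the potential for deterministic Schr\"odinger
operators on graphs with applications to ergodic and random models,
arXiv:2006.15230.

\bibitem{jackiw} Jackiw, R., Rebbi, C., Solitons with fermion number
$1/2$, Phys.~Rev.~D {\bf 13} (1976) 3398--3409.

\bibitem{karpeshina} Karpeshina, Yu., On the density of states for the
periodic Schr\"odinger operator, Ark.~Mat. {\bf 38} (2000) 111--137.

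\bibitem{ps} Parnovski, L., Shterenberg, R., Complete asymptotic
expansion of the integrated density of states of multidimensional
almost-periodic Schr\"odinger operators, Ann.~of Math. {\bf 176} (2012)
1039--1096.

\bibitem{rudin} Rudin, W., Some theorems on Fourier coefficients,
Proc.~Amer.~Math.~Soc. {\bf 10} (1959) 855--859.

\bibitem{ssw} Schlag, W., Shubin, C., Wolff, T., Frequency concentration
and location lengths for the Anderson model at small disorders,
J.~Anal.~Math. {\bf 88} (2002) 173--220.

\bibitem{tvv} Tao, T., Vargas, A., Vega, L., A bilinear approach to the
restriction and Kakeya conjectures, J.~Amer.~Math.~Soc. {\bf 11} (1998)
967--1000.

\bibitem{tropp} Tropp, J.A., User-friendly tail bounds for sums of random
matrices, Found.~Comput.~Math. {\bf 12} (2012) 389--434.

\bibitem{veselic} Veseli\'c, K., Spectral perturbation bounds for
selfadjoint operators I, arXiv:0704.0872.

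\bibitem{young} Young, L.C., An inequality of the H\"older type,
connected with Stieltjes integration, Acta Math. {\bf 67} (1936) 251--282.

\end{thebibliography}
\end{document}
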